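\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}

\title[Pseudo-isotopies and complicated symplectomorphisms]
{Pseudo-isotopies and complicated symplectomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be an oriented manifold that contains a rationally essential sphere with trivial normal bundle, of even dimension and of small even codimension. We construct a compactly supported symplectomorphism of $T^*M$ which is smoothly and formally isotopic to the identity, and which preserves the Hamiltonian isotopy class of every Lagrangian submanifold. We show that it has infinite order in the symplectic mapping class group. In particular, the subcritical Stein manifold $T^*S^{16}\times\C^2$ has infinitely many symplectic mapping classes which are smoothly trivial. The obstruction comes from the algebraic $K$-theory of the integers.
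\end{abstract}

\maketitle

\section{Introduction}\label{sec:intr}

If $L$ is an exact Lagrangian filling, then its Legendrian double $\Lambda(L,L)$ may have a complicated set of Reeb chords. Courte and Ekholm \cite{CE} showed that it is nevertheless determined up to isotopy by formal data. Their proof retracts $L$ to a subcritical isotropic skeleton, where Gromov's h-principle applies. For a similar reason, subcritical Stein manifolds are determined by formal data \cite{CiE}. One may ask whether \emph{symplectomorphisms} that live near a subcritical skeleton are equally flexible.

Write $\Symp_c(W)$ for the group of compactly supported symplectomorphisms of $W$. This group is contractible for $W=\C^2$ \cite{Gr}. Beginning with Seidel's work on Dehn twists \cite{Se}, many smoothly trivial elements of $\pi_0\Symp_c(W)$ have been found for other $W$. They are typically detected by Floer homology and by their action on Lagrangian submanifolds. Exotic spheres give further classes in the homotopy groups of $\Symp_c(W)$, with invariants in finite groups, see \cite{DE,CKS}. To our knowledge, no smoothly trivial and symplectically non-trivial example was known on a subcritical Stein manifold. We show here that there can be infinitely many.

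Call $\Psi\in\Symp_c(W,\omega)$ \emph{formally trivial} if there is a compactly supported smooth isotopy $\Psi_t$ from the identity to $\Psi$ such that the loop $\Psi_t^*\omega$ is contractible among non-degenerate $2$-forms that equal $\omega$ outside a compact set.

\begin{thm}\label{t:main}
Let $l\ge2$ and $m\ge 6l+4$ be even. Let $M$ be a connected oriented $(m+l)$-manifold without boundary, compact or not. Let $\Sigma\subset M$ be the image of an embedding of $S^m$ with trivial normal bundle, such that $[\Sigma]\neq0$ in $H_m(M;\Q)$. Then there is $\Psi\in\Symp_c(T^*M)$ with the following properties:
\begin{enumerate}
\item $\Psi$ has infinite order in $\pi_0\Symp_c(T^*M)$.
\item $\Psi$ is formally trivial, and in particular smoothly trivial.
\item The class of $\Psi$ has representatives supported in any given neighborhood of $\Sigma$, and representatives supported outside any given compact set. For every properly embedded Lagrangian $L\subset T^*M$, the image $\Psi(L)$ is Hamiltonian isotopic to $L$.
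\end{enumerate}
\end{thm}

The theorem applies for example to $M=S^{16}\times S^2$, and to its connected sum with any oriented $18$-manifold. By (3), we may take $\Psi$ to be the identity on an arbitrarily large disk bundle over such an $M$, and so it acts trivially on the compact and wrapped Fukaya categories. Thus formal data and the Fukaya category together can miss an infinite subgroup of the symplectic mapping class group. The theorem also applies to $M=S^m\times\R^l$.

\begin{cor}\label{cor:subcritical}
For $l$ and $m$ as above, the subcritical Stein manifold
\[T^*S^m\times\C^l\cong\{z_0^2+\dots+z_m^2=1\}\subset\C^{m+l+1}\]
has a formally trivial compactly supported symplectomorphism of infinite order in $\pi_0\Symp_c$.
\end{cor}

We prove Theorem \ref{t:main} by studying the Legendrian lift of the graph of $\Psi$. The proof therefore also distinguishes Lagrangian fillings.

\begin{cor}\label{cor:fillings}
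If $M$ is closed, then the graphs of the powers $\Psi^k$, $k\in\Z$, are exact Lagrangian fillings in $T^*(M\times M)$ of the unit conormal bundle of the diagonal. They are all smoothly isotopic relative to the boundary, and no two are related by a compactly supported Hamiltonian isotopy.
\end{cor}

The map $\Psi$ is built from a $(2l-1)$-parameter family of diffeomorphisms of $\R^{m+1}$ which represents the Farrell--Hsiang class \cite{FH} associated with $K_{2l+1}(\Z)\otimes\Q$. We lift the family to the cotangent bundle and let its parameters be slowly varying functions on phase space. This is a symplectic analogue of the Gromoll map. In the smooth category it destroys the class, up to finite ambiguity. In the symplectic category the class survives, and can be read off from the way in which $\Psi$ moves one family of cotangent fibers across another.

The use of generating functions to pass from Lagrangian intersections to stable pseudo-isotopies is due to Eliashberg and Gromov \cite{EG}. Its relation to Waldhausen's tube space was developed in \cite{Kr,ACGK}, and related torsion invariants of Legendrians and Lagrangians are studied in \cite{AIS,CP}. Eliashberg and Kragh have announced that pseudo-isotopy theory gives non-trivial \emph{families} of Legendrian unknots. Coupling a family from pseudo-isotopy theory to a sphere of linear functions, with a scale that varies over the parameter space, also underlies the recent counterexample to the nearby Lagrangian conjecture \cite{OAI}. What is new here is the conversion of such a family into a single compactly supported symplectomorphism, and an obstruction located away from the diagonal, where it survives rationally. Our argument needs $[\Sigma]\ne0$, and it does not decide whether $\Symp_c(\C^n)$ is connected.

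\section{Suspending diffeomorphisms}

In this section we recall the results that we use and then construct $\Psi$.

\subsection{Basic notation for generating functions and h-cobordisms}\label{sec:basics}

Call a function on $\R^k$ \emph{admissible} if it has the form
\[g(x)=\alpha x_1+h(x_2,\dots,x_k)+\theta(x),\]
where $\alpha>0$ and $\theta$ has compact support. In families we require the support of $\theta$ to be locally uniformly bounded. If $Q(v)$ is a non-degenerate quadratic form in new variables, then the \emph{stabilization} of $g$ by $Q$ is
\[\alpha x_1+h+Q(v)+\chi(v)\theta(x).\]
Here $\chi$ is a cut-off function, equal to $1$ on a large ball and with derivative so small that no new critical points appear.

If $B$ is a closed manifold and $F\colon B\times\R^k\to\R$ is a function, we write
\[\Lambda_F=\{(y,\del_yF,F)\colon \del_xF=0\}\subset J^1B=T^*B\times\R,\]
and we denote the last coordinate on $J^1B$ by $u$. For a generic family $F$ of admissible functions, $\del_xF$ vanishes transversely and its zero set embeds in $J^1B$ as a closed Legendrian submanifold. We use Chekanov's homotopy lifting theorem \cite{Ch}, see also \cite[Theorem 4.1.1]{EG}, in its form for functions that are linear at infinity \cite{JT,ST}.

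\smallskip
\noindent\textbf{(A)} \emph{Let $F$ be generic in this sense and equal to $x_1$ outside a compact set, and let $\Phi_t$ be a contact isotopy of $J^1B$. Then there is a path $F_t$ of families of admissible functions such that $F_0$ is a stabilization of $F$ and $\Lambda_{F_t}=\Phi_t(\Lambda_F)$.}
\smallskip

A \emph{partition} of $\R^k$ is a closed domain with smooth boundary that agrees with the half space $\{x_1\le0\}$ outside a compact set. Let $\lambda$ be a regular value of an admissible function $g$. Using $\alpha x_1+h-\lambda$ as a new first coordinate, we view $\{g\le\lambda\}$ as a partition. It is the half space itself if $|\lambda|$ is sufficiently large. Stabilization of functions by $\pm v^2$ induces Waldhausen's two stabilizations of partitions, see \cite{Wa} and \cite[Sections 3 and 4]{ACGK}.

The space $\HH_k$ of partitions isotopic to the half space is the space of trivial h-cobordisms on $D^{k-1}$. It is a classifying space for the pseudo-isotopy group $C(D^{k-1})$. Its colimit $\HH$ under stabilization by $+v^2$ is the stable h-cobordism space of a point, a connected infinite loop space.

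A \emph{tube} is a partition isotopic to the half space with one trivial handle attached. For example, the disjoint union of the half space and a ball is a tube, with a handle of index $0$. Let $\TT$ be the colimit of the spaces of tubes under both stabilizations. Implanting partitions in a chart along the boundary of a fixed tube gives a map $j\colon\HH\to\TT$. The following is Waldhausen's tube fibration \cite[Section 3]{Wa}, see also \cite{Kr}. Here $\mathrm{BG}$ is the classifying space for stable spherical fibrations.

\smallskip
\noindent\textbf{(B)} \emph{There is a homotopy fiber sequence $\HH\xrightarrow{\,j\,}\TT\to\mathrm{BG}$.}
\smallskip

The homotopy groups of $\mathrm{BG}$ are finite. Thus, if $f\colon Y\to\HH$ is such that $j\circ f$ is null-homotopic, then $f$ vanishes on rational homology in positive degrees.

Let $\phi_b$, $b\in\R^{2l-1}$, be a smooth family of diffeomorphisms of $\R^{m+1}$ with $\phi_b(x)=x$ unless $|b|<1$ and $|x|<1$. Viewing $\phi_b$ as a pseudo-isotopy in the $x_1$-direction, we get a class
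\[[\phi]\in\pi_{2l-1}C(D^m)=\pi_{2l}\HH_{m+1},\]
and we use the same notation for its image in $\pi_{2l}\HH$.

\smallskip
\noindent\textbf{(C)} \emph{If $l\ge2$ and $m\ge6l+4$ are even, then there is such a family for which $[\phi]\in\pi_{2l}\HH$ has infinite order.}
\smallskip

Indeed, $\pi_{2l}\HH\otimes\Q\cong K_{2l+1}(\Z)\otimes\Q\cong\Q$ by \cite{WJR,Bo}. The map $\pi_{2l}\HH_{m+1}\to\pi_{2l}\HH$ is an isomorphism by Igusa's stability theorem \cite{Ig}. In this stable range, $\pi_{2l-1}\Diff_\del(D^m)$ is a torsion group for even $m$ \cite{FH}. Statement (C) then follows from the fibration
\[\Diff_\del(D^{m+1})\to C(D^m)\to\Diff_\del(D^m).\]

We will compute classes in $\pi_{2l}\HH$ in the following form. Let $g_y$, $y\in\R^{2l}$, be a family of admissible functions. Suppose that the set $K$ of those $y$ for which $g_y$ has a critical point is compact. Pick a ball $D$ that contains $K$ in its interior, and a function $\lambda\colon D\to\R$ which is very negative on $K$ and very positive on $\del D$. Then $\lambda(y)$ is a regular value of $g_y$, and the partitions $\{g_y\le\lambda(y)\}$ define a class
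\[[g]\in\pi_{2l}\HH.\]
This class does not depend on $D$ or $\lambda$. It is unchanged by homotopies during which $K$ stays in a fixed compact set, by adding a function of $y$, by multiplying by a positive function of $y$, and by stabilizing with positive definite forms.

\begin{lem}\label{l:linear}
The family $g_{t,b}=(1-t)x_1+t\,x_1\circ\phi_b$, with $(t,b)\in(0,1)\times\R^{2l-1}$, has class $\pm[\phi]$.
\end{lem}

\begin{proof}
There are no critical points for $t$ near $0$ or $1$, or for $|b|\ge1$. Extend the family so that it is independent of $t$ for $t\le0$ and for $t\ge1$. Take $\lambda$ very negative on $[0,1]\times\{|b|\le1\}$. We have $g_{t,b}=x_1$ for $t\le0$ and for $|b|\ge1$. Hence the only partitions that differ from the half space occur for $t>1$, and they form the family
\[(\lambda,b)\mapsto\phi_b^{-1}\{x_1\le\lambda\},\qquad |\lambda|\le1,\quad |b|\le1.\]
This is the bundle of h-cobordisms over $S^{2l}$ with clutching function $\phi^{\pm1}$.
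\end{proof}

\subsection{The suspension construction}\label{sec:susp}

Let $n=m+l$ and consider the open set
\[U=(\R^{m+1}\setminus\{0\})\times\R^{l-1}\subset\R^n,\qquad U\cong S^m\times\R^l.\]
We write $z=(\xi,q)$ for points of $U$ and $X=(x,p)\in\R^{m+1}\times\R^{l-1}$ for covectors. Given a family $\phi$ as above and $\epsilon>0$, put $\delta=\epsilon e^{-1/\epsilon}$ and
\[b=(\epsilon\log|\xi|,\,\delta q,\,\delta p)\in\R^{2l-1}.\]
Define functions on $U\times\R^n$ by
\[\sigma(z,X)=\langle\xi,\phi_b(x)-x\rangle,\qquad S(z,X)=\langle z,X\rangle+\sigma(z,X).\]
Then $\sigma$ has compact support, and $|\xi|\le e^{1/\epsilon}$ on this support. We compute
\begin{align*}
\del_\xi S&=\phi_b(x)+\epsilon\,\langle\xi,\del_{b_0}\phi_b(x)\rangle\,\frac{\xi}{|\xi|^2},\\
\del_qS&=p+\delta\,\langle\xi,\del_{b_1}\phi_b(x)\rangle,
\end{align*}
where $b_0$ and $b_1$ are the first two components of $b\in\R\times\R^{l-1}\times\R^{l-1}$. The mixed Hessian $\del_X\del_zS$ therefore differs from $d\phi_b(x)\oplus\id$ by $O(\epsilon)$, uniformly, and it is invertible for small $\epsilon$. Note also that $\del_xS=d\phi_b(x)^{T}\xi\neq0$, so that $\del_XS\in U$.

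It follows that
\[(z,X)\mapsto(z,\del_zS)\qquad\text{and}\qquad(z,X)\mapsto(\del_XS,X)\]
are local diffeomorphisms of $U\times\R^n=T^*U$. They equal the identity outside a compact set, so they are diffeomorphisms. We define $\Psi_\phi\in\Symp_c(T^*U)$ by
\begin{equation}\label{eq:psi}
\Psi_\phi(z,\del_zS)=(\del_XS,X).
\end{equation}

If $\phi$ varies by a homotopy, or if $\epsilon$ decreases, then $\Psi_\phi$ varies by a compactly supported symplectic isotopy. Suppose that $\phi$ is the juxtaposition of two families $\phi'$ and $\phi''$, supported on opposite sides of a coordinate hyperplane in the variable $b_1$. Then $\Psi_{\phi'}$ and $\Psi_{\phi''}$ are supported over disjoint subsets of $U$, and their product is $\Psi_\phi$. We have thus defined a homomorphism
\begin{equation}\label{eq:hom}
\pi_{2l-1}\Diff_c(\R^{m+1})\to\pi_0\Symp_c(T^*U).
\end{equation}

The next lemma recovers $[\phi]$ from $S$. Let $e_1\in\R^{m+1}$ be the first basis vector, and consider the two slices
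\[P_\pm=\{(\pm re_1,q)\colon r>0,\ q\in\R^{l-1}\}\subset U.\]

\begin{lem}\label{l:class}
The family of admissible functions
\[g_{z,w}(X)=\langle w-z,X\rangle-\sigma(z,X),\qquad (z,w)\in P_-\times P_+\cong\R^{2l},\]
has class $\pm[\phi]$.
\end{lem}

\begin{proof}
Write $z=(-r'e_1,q')$, $w=(re_1,q)$ and $p_0=q'-q$. Then
\[g_{z,w}=(r+r')x_1-\langle p_0,p\rangle+\theta,\qquad\theta=r'(x_1\circ\phi_b-x_1),\]
where $b=(\epsilon\log r',\delta q',\delta p)$. The functions $\theta$ and $\del_p\theta$ are bounded uniformly in the parameters. The $x$-derivative of $g_{z,w}$ is $r\,dx_1+r'\,d(x_1\circ\phi_b)$. It can vanish only if $|b|<1$ and $r/r'$ lies in a fixed compact subset of $(0,\infty)$. These conditions confine $r$, $r'$, $q'$ and $p$ to compact sets.

First add $\frac s2|p|^2$, for $s\in[0,1]$. At a critical point we have $p_0=sp+\del_p\theta$, so $p_0$ is bounded as well. Hence $K$ stays in a compact set during this homotopy. Up to a function of the parameters, we arrive at
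\[(r+r')x_1+\tfrac12|p-p_0|^2+\theta.\]
At a critical point of this function, $|p-p_0|$ is bounded by a constant. We may therefore multiply $\theta$ by a slowly varying cut-off function $\chi(p-p_0)$ without changing the critical points.

Next replace the variable $p$ inside $b$ by $(1-s)p+sp_0$, for $s\in[0,1]$. At a critical point, $|p-p_0|$ is still bounded. The $x$-derivative confines $r$, $r'$, $q'$ and $(1-s)p+sp_0$ to compact sets, and so $K$ again stays in a compact set.

At $s=1$ we obtain, after translating $p$, a stabilization by $\frac12|p|^2$ of the family
\[rx_1+r'\,x_1\circ\phi_b,\qquad b=(\epsilon\log r',\delta q',\delta p_0).\]
Now $t=r'/(r+r')$ and $b$ are coordinates on $P_-\times P_+$. Divide by $r+r'$ and apply Lemma \ref{l:linear}.
\end{proof}

\section{Proofs of Theorem \ref{t:main}(1) and Corollaries \ref{cor:subcritical} and \ref{cor:fillings}}\label{sec:proof}

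Identify $U$ with a tubular neighborhood of $\Sigma$, so that $\Sigma=\{|\xi|=1,\,q=0\}$. Extend $\Psi_\phi$ by the identity to $T^*M$. For $\Psi\in\Symp_c(T^*M)$, the graph
\[\Gamma_\Psi=\{(z,-X;\Psi(z,X))\}\subset T^*(M\times M)\]
is Lagrangian and agrees with the conormal bundle of the diagonal outside a compact set. Since $H^1_c(T^*M;\R)=0$, the Liouville form has a unique compactly supported primitive on $\Gamma_\Psi$. We write $\Lambda_\Psi\subset J^1(M\times M)$ for the corresponding Legendrian lift. By \eqref{eq:psi}, the part of $\Lambda_{\Psi_\phi}$ over $U\times U$ is generated by
\[\langle w-z,X\rangle-\sigma(z,X),\]
with base variables $(z,w)$ and fiber variable $X$.

\begin{prop}\label{p:main}
If $[\phi]\in\pi_{2l}\HH$ has infinite order, then no compactly supported contact isotopy of $J^1(M\times M)$ takes $\Lambda_{\Psi_\phi}$ to $\Lambda_{\id}$.
\end{prop}

\subsection{Proof of Proposition \ref{p:main}}

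Write $\Psi=\Psi_\phi$, and suppose that $\Phi_t$ is such an isotopy. For $\rho>0$ let
\[U_\rho=\{(\xi,q)\in U\colon|\log|\xi||\le\rho,\ |q|\le\rho\}.\]
Fix $\rho$ so that $\sigma$ is supported over the interior of $U_\rho$. Then $\Psi$ is supported there too, and hence
\begin{equation}\label{eq:stay}
z\in\operatorname{int}U_\rho\quad\Longrightarrow\quad z+\del_X\sigma(z,X)\in\operatorname{int}U_\rho.
\end{equation}

We may assume that $M$ is closed. If it is not, pick a compact connected codimension $0$ submanifold $M_0$ whose interior contains $U_{\rho+3}$, and such that $\Phi_t$ is supported over the interior of $M_0\times M_0$. The double of $M_0$ retracts to $M_0$, so $[\Sigma]$ is non-zero in its rational homology. Replace $M$ by this double.

\subsubsection*{Step 1: A test cycle}
By Poincar\'e duality and Thom's representability theorem, there is a closed connected oriented $l$-manifold $C$ with a map to $M$ whose intersection number $d$ with $\Sigma$ is non-zero. Make the map transverse to $\Sigma$, move all intersection points along $\Sigma$ to $\pm e_1$, and expand a thin tubular neighborhood of $\Sigma$. This gives two maps $\gamma_\pm\colon C\to M$ such that $\gamma_\pm^{-1}(U_{\rho+2})$ is a union of disks, each mapped diffeomorphically to
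\[D_\pm=P_\pm\cap U_{\rho+2}.\]
Since $2l<n$, we may assume that $\gamma_-$ and $\gamma_+$ have disjoint images.

Let $Y=C\times C$ and map it to $M\times M$ by $\gamma_-\times\gamma_+$. The image misses the diagonal. Let $D=D_-\times D_+$. Collapsing everything outside the preimage of $D$ gives a map
\[\pi\colon Y\to D/\del D\cong S^{2l}\]
of degree $\pm d^2\neq0$.

\subsubsection*{Step 2: A generating function}
We extend the generating function of $\Lambda_\Psi$ to all of $M\times M$. This creates additional fiberwise critical points, which we place out of reach of $\Phi_t$.

Pick a metric on $M$ which is Euclidean on $U_{\rho+3}$, and let $\NN_\eta\subset M\times M$ be the set of pairs at distance at most $\eta$. Take $\eta>0$ small, in particular so small that $\NN_{3\eta}$ misses the image of $Y$. Pick a smooth section $\zeta(z,w)\in T_zM$ over $M\times M$ with
\[\zeta=\exp_z^{-1}w\ \text{ on }\NN_{3\eta},\qquad\zeta=w-z\ \text{ on }U_{\rho+2}\times U_{\rho+2}.\]
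Pick also a function $\beta\colon M\times M\to[0,1]$ with
\begin{align*}
\beta&=0\quad\text{near }\NN_\eta\cup(U_\rho\times U_\rho),\\
\beta&=1\quad\text{outside }\NN_{2\eta}\cup(U_{\rho+1}\times U_{\rho+1}).
\end{align*}
For small $\eta$, the following holds on the set $\{\beta<1\}$: the section $\zeta$ vanishes only on the diagonal, $|\zeta|\ge\eta$ outside $\NN_\eta$, and $z\in U_\rho$ implies $w\in U_{\rho+1}$.

Choose a Euclidean bundle $E$ and a trivialization $T^*M\oplus E\cong M\times\R^k$. We write $(X,v)$ for elements of $T_z^*M\oplus E_z$. Let $\chi(v)$ be a cut-off function of $|v|$, equal to $1$ near $0$, such that $|\nabla\chi|\sup|\sigma|<2|v|$ for $v\ne0$. Fix $a>0$ so large that:
\begin{itemize}
\item $|\langle\zeta,X\rangle|+|v|^2+|\sigma|<a$ on the support of $\chi\sigma$, for all $w$;
\item $\Phi_t$ is supported in the set where $|u|<a$ and the covector has length less than $a$.
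\end{itemize}
Finally take $R$ large compared with all previous choices. In particular $R>2a$, $R\eta>a$, and $|X|<R$ on the support of $\sigma$. Let $\kappa\colon[0,\infty)\to[0,\infty)$ be smooth and convex, zero on $[0,R]$, and of quadratic growth. Define
\begin{align*}
g^0&=\langle\zeta,X\rangle+|v|^2+\kappa(|X|),\\
g&=g^0-\chi(v)\sigma(z,X),\\
f&=g-R\beta.
\end{align*}
On each fiber, $g^0$ is convex and $f$ is proper and bounded below.

All fiberwise critical points of $f$ have $v=0$. At those with $|X|\le R$ we have $\zeta=\del_X\sigma$ and $|g|<a$. At those with $|X|>R$ we have $|\zeta|=\kappa'(|X|)$, and by convexity
\[g=\kappa(|X|)-|X|\kappa'(|X|)\le-R|\zeta|.\]
Each critical point is therefore of one of the following four types.
\begin{enumerate}
\item[(a)] $\beta=1$. Then $f<a-R<-a$.
\item[(b)] $\beta<1$ and $|X|\le R$. If $z\notin\operatorname{int}U_\rho$, then $\zeta=0$ and $w=z$. Otherwise $w=z+\del_X\sigma$, which lies in $U_\rho$ by \eqref{eq:stay}. In both cases $\beta=0$ near $(z,w)$. The corresponding point of $\Lambda_f$ thus lies on $\Lambda_\Psi$, and $|f|<a$.
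\item[(c)] $\beta<1$, $|X|>R$ and $(z,w)\notin\NN_\eta$. Then $f\le-R\eta<-a$.
\item[(d)] $|X|>R$ and $(z,w)\in\NN_\eta$. Here $\del_wf=(d_w\zeta)^TX$ has length at least $R/2>a$. The corresponding point of $\Lambda_f$ lies outside the support of $\Phi_t$, and it does not lie over $Y$.
\end{enumerate}

We now make $f$ linear at infinity. Denote the coordinates on $\R^k$ by $x_1,\dots,x_k$. Pick a ball in $\R^k$ outside of which $f>a+1$, and translate it, together with $f$, into $\{x_1>a+1\}$. Choose a function $F$ on $M\times M\times\R^k$ which equals the translated $f$ on this ball, equals $x_1$ on $\{x_1\le a+1\}$ and outside a compact set, and is at least $a+1$ elsewhere. The new critical points have $F>a$.

\subsubsection*{Step 3: Two homotopic families of tubes}
Only the points of type (b) are moved by $\Phi_t$. They remain in $\{|u|<a\}$, and at $t=1$ they lie on $\Lambda_{\id}$, hence over the diagonal. All other points of $\Lambda_F$ over $Y$ have $|u|>a$. We conclude that:
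\begin{itemize}
\item for all $t$, the set $\Phi_t(\Lambda_F)$ has no point over $Y$ with $u=\pm a$;
\item the set $\Phi_1(\Lambda_F)$ has no point over $Y$ with $|u|\le a$.
\end{itemize}
By compactness, both properties persist under small perturbations of $F$. We may therefore take $F$ generic and apply (A) to obtain a path $F_t$.

By the first property, $\pm a$ are regular values of $F_t$ on all fibers over $Y$. The sublevel sets $\{F_t\le\pm a\}$ thus give two homotopies of $Y$-families of partitions. By the second property, $F_1$ has no critical value in $[-a,a]$ over $Y$. Moving the level from $-a$ to $a$ then gives a homotopy between the two families at $t=1$. Hence
\begin{equation}\label{eq:tubes}
\{F\le-a\}\quad\text{and}\quad\{F\le a\}
\end{equation}
are stably homotopic as families of partitions parametrized by $Y$. Each is the disjoint union of a half space and the domain
\[\{f\le\pm a\}=\{g\le R\beta\pm a\}.\]

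\subsubsection*{Step 4: Computing the two families}
By the choice of $a$, we have $\{g\le\lambda\}=\{g^0\le\lambda\}$ whenever $|\lambda|\ge a$. Over $Y$, all the levels $R\beta\pm a$ lie above the minimum of $g^0$. Indeed, this minimum is never positive, and it is at most $-R\eta<-a$ where $\beta<1$.

It follows that $\{g\le R\beta+a\}$ is a smooth convex body for every point of $Y$. Smooth convex bodies form a contractible space. The second family in \eqref{eq:tubes} is therefore a null-homotopic map $Y\to\TT$.

Consider next the first family, at the level $\lambda=R\beta-a$. Over the image of $Y$, we have $\beta=1$ outside the interior of $D$. There $\lambda>a$, and the domain is convex. Up to homotopy the family thus factors through $\pi\colon Y\to D/\del D$.

Over $D$ we may replace $\lambda$ by $\min(\lambda,a)$, since this changes only convex domains, and through convex domains. The domain $\{g\le\lambda\}$ then differs from the convex body $\{g^0\le\lambda\}$ only in the support of $\chi\sigma$. In the region $|X|\le R$ we have
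\[g=\langle w-z,X\rangle+|v|^2-\chi(v)\sigma(z,X),\]
which is a positive stabilization of the family in Lemma \ref{l:class}. Since $R$ is large, our domain is obtained from the convex body by implanting the partition defined by this admissible function at the level $\lambda$. The convex bodies and the charts used for implanting are parametrized by the disk $D$, so they can be deformed to constant ones.

By \eqref{eq:stay}, the admissible function has critical points only for $(z,w)\in U_\rho\times U_\rho$, where $\lambda=-a$. On $\del D$ we have $\lambda=a$. Hence the implanted partitions represent the class of Lemma \ref{l:class}. The first family in \eqref{eq:tubes} is therefore
\[Y\xrightarrow{\ \pi\ }S^{2l}\xrightarrow{\ \pm[\phi]\ }\HH\xrightarrow{\ j\ }\TT.\]

By Step 3, this map is null-homotopic. By (B), the map $[\phi]\circ\pi$ then vanishes on $H_{2l}(Y;\Q)$. As $\pi$ has non-zero degree, the rational Hurewicz image of $[\phi]$ is zero. But the rational Hurewicz map of the connected H-space $\HH$ is injective, and $[\phi]$ has infinite order. This contradiction proves the proposition.\qed

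\subsection{Proof of Theorem \ref{t:main}(1)}
Choose $\phi$ as in (C) and let $\Psi=\Psi_\phi$. For $k\neq0$, the power $\Psi^k$ is isotopic to $\Psi_{k\phi}$ by \eqref{eq:hom}, and $[k\phi]$ has infinite order. A compactly supported symplectic isotopy from $\Psi_{k\phi}$ to the identity would give a Legendrian isotopy from $\Lambda_{\Psi_{k\phi}}$ to $\Lambda_{\id}$ that is fixed outside a compact set. This would extend to a compactly supported contact isotopy, contradicting Proposition \ref{p:main}.\qed

\medskip
In Section \ref{sec:flex} we show that (2) and (3) hold after $\phi$ is replaced by a non-zero multiple. The argument above applies equally to that multiple.

\subsection{Proof of Corollaries \ref{cor:subcritical} and \ref{cor:fillings}}
Corollary \ref{cor:subcritical} is the case $M=S^m\times\R^l$ of Theorem \ref{t:main}.

For Corollary \ref{cor:fillings}, the graphs are smoothly isotopic by Theorem \ref{t:main}(2). Suppose that a compactly supported Hamiltonian isotopy takes $\Gamma_{\Psi^i}$ to $\Gamma_{\Psi^{i'}}$. Conjugate it by $\id\times\Psi^{-i'}$ to get one that takes $\Gamma_{\Psi^{i-i'}}$ to $\Gamma_{\id}$. This lifts to a Legendrian isotopy from $\Lambda_{\Psi^{i-i'}}$ to $\Lambda_{\id}$, fixed outside a compact set. As above, Proposition \ref{p:main} gives $i=i'$.\qed

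\begin{rem}
Suppose that $M$ contains $r$ disjoint spheres as in Theorem \ref{t:main}, with linearly independent classes in $H_m(M;\Q)$. The corresponding symplectomorphisms have disjoint supports, and they generate a subgroup $\Z^r\subset\pi_0\Symp_c(T^*M)$. To see this, run the proof of Proposition \ref{p:main} with $\sigma$ the sum of the $r$ local functions, making the choices of Steps 1 and 2 near each sphere. Take $C$ to have non-zero intersection number with exactly one of the spheres. The others then contribute collapse maps of degree zero in Step 4.
\end{rem}

\section{Flexibility of the suspension}\label{sec:flex}

In this section we prove parts (2) and (3) of Theorem \ref{t:main}. They use only that $\Psi$ is supported in $T^*U\cong T^*S^m\times\C^l$.

\subsection{Proof of Theorem \ref{t:main}(2)}
We show that every element of $\Symp_c(T^*U)$ has a formally trivial power. The manifold $T^*U$ is the interior of $P=S^m\times D^{m+2l}$. The cohomology of $(P,\del P)$ is concentrated in the two degrees $i=m+2l$ and $i=2n$, both of which are even and larger than $m$.

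We first check that $\pi_0\Diff_\del(P)$ is finite. By Cerf's theorem \cite{Ce}, it is the group of pseudo-isotopy classes of diffeomorphisms relative to the boundary. Its image in the group of self-homotopy equivalences relative to the boundary is finite by obstruction theory, because $P\simeq S^m$ and $\pi_i(S^m)$ is finite for even $i>m$. The kernel is a quotient of the structure set of $P\times[0,1]$ relative to the boundary. This set is finite by the surgery exact sequence \cite{Wall}. Indeed, the normal invariants are built from the groups $\pi_{i+1}(\mathrm{G}/\mathrm{O})$, which are finite since $i+1$ is odd, and the $L$-group acts through the finite group $bP_{2n+2}$.

After passing to a power, we thus have a smooth isotopy $\Psi_t$ from the identity to $\Psi$. Let $\mathcal A$ be the space of non-degenerate $2$-forms on $T^*U$ that equal $\omega$ outside a compact set. Concatenating the isotopies $\Psi^s\circ\Psi_t$, $s=0,\dots,k-1$, gives an isotopy from the identity to $\Psi^k$. Its loop in $\mathcal A$ is the $k$-fold iterate of $\Psi_t^*\omega$. It therefore suffices to show that $\pi_1\mathcal A$ is finite.

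By obstruction theory, $\pi_1\mathcal A$ is built from the groups $\pi_{i+1}(SO(2n)/U(n))$ for the two values of $i$. For $i=m+2l$, this is an odd degree homotopy group of $SO/U$, and it is finite by Bott periodicity. For $i=2n$, it lies between $\pi_{2n+1}SO(2n)$ and $\pi_{2n}U(n)$ in an exact sequence. Both groups are finite since $n$ is even.

By \eqref{eq:hom}, a power of $\Psi_\phi$ is isotopic to the suspension of the corresponding multiple of $\phi$. This proves (2).\qed

\subsection{Proof of Theorem \ref{t:main}(3)}
The standard Liouville flow on $T^*S^m\times\C^l$ is complete, and in negative time it contracts each compact set into any given neighborhood of $\Sigma$. Conjugating $\Psi$ by this conformally symplectic flow gives a path in $\Symp_c(T^*U)$. Thus $\Psi$ is isotopic to a symplectomorphism supported in any given neighborhood of $\Sigma$.

Let $L\subset T^*M$ be a properly embedded Lagrangian. Since $\dim\Sigma+\dim L<2n$, a generic small Hamiltonian isotopy moves $\Sigma$, and hence a neighborhood of $\Sigma$, off $L$. Conjugating by this isotopy, we find a representative $\Psi'$ of the class of $\Psi$ whose support misses $L$. The isotopy from $\Psi$ to $\Psi'$ is Hamiltonian since $H^1_c(T^*M;\R)=0$, and it takes $\Psi(L)$ to $\Psi'(L)=L$.

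Finally, take $L$ to be the zero section and conjugate $\Psi'$ by the Liouville flow of $T^*M$ for large positive time. This moves the support outside any given compact set.\qed

\end{document}
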